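\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,theorem,mathrsfs}
\theoremstyle{change}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{cor}[thm]{Corollary.}
\numberwithin{equation}{section}
\makeatletter
\renewcommand\section{\@startsection{section}{1}{\z@}%
 {3.25ex \@plus1ex \@minus.2ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\bP{\mathbb P}\def\bE{\mathbb E}\def\bA{\mathbb A}
\def\cn{\C^n}\def\ve{\varepsilon}\def\what{\widehat}
\def\sP{\mathscr P}\def\sC{\mathscr C}\def\sG{\mathscr G}\def\sD{\mathscr D}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\centerline{\large\sc The Polynomial Hulls of Brownian Curves}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
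\end{center}

\begin{abstract}
Almost every Brownian arc and almost every Brownian loop in $\cn$, $n\geq2$, is
proved to be polynomially convex, with every continuous function on it a uniform
limit of polynomials. In particular, two independent complex Brownian motions
generate $\sC[0,1]$ as a uniform algebra. More generally, with probability one the
union of a Brownian arc with any compact convex set is polynomially convex. It
follows that Carleman approximation by entire functions is possible on the whole
Brownian path.
\end{abstract}

\section{Introduction.}
By theorems of Wermer \cite{W2}, Stolzenberg \cite{Stz}, and Alexander \cite{A1}, an
arc in $\cn$ is polynomially convex if it is, respectively, real-analytic, smooth, or
rectifiable. Some hypothesis is needed, for Wermer \cite{W1} and Rudin \cite{Ru}
found arcs in $\C^3$ and $\C^2$ with nontrivial hull. Among rectifiable simple closed
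curves in $\cn$, $n\geq 2$, polynomial convexity is the typical case: Izzo and Stout
\cite{IS} proved that it holds on a dense open set. The positive results all rest on
the fact that the hull of a curve of finite length is obtained by adjoining an
analytic variety. Without finite length there is no such structure theorem, and small
dimension is no substitute, since a Cantor set of Hausdorff dimension one can have a
hull with interior points \cite{J}. Polynomially convex curves that are far from
rectifiable can be constructed \cite{I}, but constructions do not tell us whether
\emph{almost every} continuous curve is polynomially convex.

This paper answers that question for Wiener measure, in every dimension $n\geq2$.
Almost every Brownian arc and almost every Brownian loop is polynomially convex, and
the polynomials are dense in the continuous functions on it. These curves have
Hausdorff dimension two, and the coordinate projections of each of their subarcs
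separate the plane into infinitely many pieces. We also show that a Brownian arc can
be adjoined to any compact convex set without creating a hull, and we deduce a
Carleman approximation theorem.

As in Wermer's method, we project the hull to a coordinate plane and approach it from
the unbounded complementary component. But no arc of the projected curve is available
to be crossed, and we produce no analytic structure. Instead, the Gaussian free field
supplies a set of very small dimension, depending only on the first coordinate of the
path, that meets the outer boundary of the projected hull. Over every point of so
small a set, the second coordinate assumes, at arbitrarily small scales, a shape that
cuts the hull off.

Section~2 fixes notation, and Section~3 contains the statements of the results. In
Section~4 they are reduced to two probabilistic lemmas, which are proved in
Sections~5 and~6.

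\section{Terminology and Notation.}
For a compact set $K\subset\cn$, the \emph{polynomial hull} $\what K$ consists of the
points $x$ with $|P(x)|\leq\max_K|P|$ for all polynomials $P$, and $K$ is
\emph{polynomially convex} if $\what K=K$. The closure of the polynomials in $\sC(K)$
is $\sP(K)$; its spectrum is $\what K$. Our reference for these matters is \cite{St}.

The boundary of a set $E$ is $bE$, and $\dim E$ is its Hausdorff dimension. The
\emph{outer boundary} of a compact set $E\subset\C$ is the boundary of the unbounded
component of $\C\setminus E$. A \emph{continuum} is a compact connected set with more
than one point. We use a few elementary facts about continua, for which see \cite{N}.
The coordinate functions on $\C^2$ are $z$ and $w$.

A \emph{Brownian motion} $\gamma$ in $\cn$ is a standard Brownian motion in
$\R^{2n}$, started at $0$ unless the context indicates otherwise. The \emph{Brownian
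loop} is the closed curve $\gamma(t)-t\gamma(1)$, $0\leq t\leq1$. For $n\geq2$,
almost surely $\gamma$ is injective and tends to infinity \cite{MP}. When $n=2$ we
write $\gamma=(Z,W)$. We need the following facts about the planar case.

\begin{thm}\label{facts}
Let $Z$ be a Brownian motion in $\C$.

{\rm(a)} Almost surely the range of $Z$ has area zero.

{\rm(b)} If $f$ is a nonconstant entire function, then $f\circ Z$ is a Brownian
motion run with a continuous, strictly increasing clock.

{\rm(c)} Almost surely $\dim Z(S)=2\dim S$ for all sets $S\subset[0,1]$.

{\rm(d)} Almost surely there are uncountably many $\tau\in(0,1)$ with
$Z[0,\tau)\cap Z(\tau,1]=\emptyset$.
\end{thm}

Parts (a) and (b) are due to L\'evy and (c) to Kaufman; see \cite{MP}. The times in
(d) are called \emph{cut times}. Burdzy \cite{B} discovered them, and Lawler \cite{L}
showed that they form a set of positive dimension.

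\section{Main Results.}
Our main theorem concerns Brownian arcs.

\begin{thm}\label{arc}
Let $\gamma$ be a Brownian motion in $\cn$, $n\geq2$. Almost surely, for every $T>0$
the arc $K=\gamma[0,T]$ is polynomially convex and satisfies $\sP(K)=\sC(K)$.
\end{thm}

Thus every continuous function on $[0,1]$ is a uniform limit of polynomials in $Z$
and $W$, with no use of complex conjugates. The theorem is false for $n=1$, because a
planar Brownian path separates the plane. We obtain it as the case $L=\emptyset$ of a
stronger result.

\begin{thm}\label{convex}
Let $\gamma$ be a Brownian motion in $\cn$, $n\geq2$. Almost surely the following
holds for every $T>0$ and every compact convex set $L\subset\cn$. The set
$K=L\cup\gamma[0,T]$ is polynomially convex, and $\sP(K)$ contains every continuous
function on $K$ that vanishes on $L$.
\end{thm}

The set $L$ may be chosen after the path is known. A smooth arc need not have this
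property, as a semicircle and its diameter show.

For closed curves we get a counterpart, in the sense of measure, of the density
theorem of Izzo and Stout.

\begin{cor}\label{loop}
Almost surely the Brownian loop in $\cn$, $n\geq2$, is a polynomially convex simple
closed curve $K$ with $\sP(K)=\sC(K)$.
\end{cor}

By \cite[Theorem~3.1]{IS}, a polynomially convex simple closed curve cannot be
approximated uniformly by rectifiable simple closed curves with nontrivial hull. So
even the uniform closure of the latter family has measure zero for the law of the
Brownian loop.

Our last result was proved for smooth curves tending to infinity by Alexander
\cite{A2} and for locally rectifiable ones by Gauthier and Zeron \cite{GZ}.

\begin{cor}\label{carleman}
Almost surely the path $\Gamma=\gamma[0,\infty)$ of a Brownian motion in $\cn$,
$n\geq2$, has this property: for all continuous functions $f:\Gamma\to\C$ and
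$\ve:\Gamma\to(0,\infty)$ there is an entire function $g$ with $|f-g|<\ve$ on
$\Gamma$.
\end{cor}

\section{Hulls of Brownian Arcs.}
We begin by describing the shape that cuts off a hull. Put
$$\Pi=\{w\in\C:|\re w|\leq1,\ |\im w|\leq\tfrac1{10}\}.$$
A path $\omega:[a,b]\to\C$ is a \emph{link} if $|\im\omega|<\frac1{20}$, if
$\re\omega(b)>1$, and if for some $\tau\in(a,b)$ the sets $\omega[a,\tau)$,
$\{\omega(\tau)\}$, $\omega(\tau,b]$ are pairwise disjoint and
$$-\tfrac1{10}<\re\omega<\tfrac13\ \text{ on }[a,\tau],\qquad
\re\omega>\tfrac1{10}\ \text{ on }[\tau,b].$$
It is a \emph{reversed link} if $s\mapsto-\omega(-s)$ is a link.

Let $K\subset\C^2$ be compact, and let $x_0\in K$. A \emph{trap} for $K$ at $x_0$ is
a set $Q=\{|z'|\leq1,\ w'\in\Pi\}$, where $z'$ and $w'$ are nonconstant affine
functions of $z$ and of $w$ respectively, such that:
\begin{itemize}
\item[(T1)] $z'(x_0)=0$ and $|w'(x_0)|<\frac1{20}$.
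\item[(T2)] Some continuous subharmonic function $u$ on $\C$ satisfies $u\geq2$ on
the horizontal sides of $\Pi$ and $u(w')\leq|z'|^{1/4}$ on $K$.
\item[(T3)] $K\cap Q$ is contained in a path on which $|z'|\leq10^{-16}$ and whose
$w'$-coordinate consists of three consecutive parts: a reversed link, a path in the
disc $|w'|<\frac1{20}$, and a link.
\end{itemize}

Theorem~\ref{convex} rests on three lemmas. The first is proved at the end of this
section, the others in Sections~5 and~6.

\begin{lem}\label{trap}
Let $K\subset\C^2$ be compact, let $\Sigma$ be a component of $\what K\setminus K$,
and let $\zeta$ lie on the outer boundary of $z(\overline\Sigma)$. There is a point
$x_0\in K$ with $z(x_0)=\zeta$ such that every trap for $K$ at $x_0$ contains
$\Sigma$.
\end{lem}

\begin{lem}\label{cuts}
Let $\beta>0$. For almost every planar Brownian path $Z$ there is a set $F\subset\C$
with $\dim F\leq\beta$ that meets every continuum contained in $Z[0,1]$.
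\end{lem}

\begin{lem}\label{exist}
There is a $\beta>0$ such that for almost every $Z$, and every set $S\subset[0,1]$
with $\dim S<\beta$, almost every $W$ has the following property. If $t_0\in S$ and
$L\subset\C^2$ is a compact set with $Z(t_0)\notin z(L)$, then $L\cup\gamma[0,1]$ has
traps at $\gamma(t_0)$ of arbitrarily small diameter.
\end{lem}

\pf{Proof of Theorem~\ref{convex}.}
Suppose first that $n=2$, and fix $L$ and $T$. We claim that almost surely
\begin{equation}\label{proj}
z(\what K)=z(K).
\end{equation}
By scaling we may take $T=1$. The hull depends upper semicontinuously on $K$, so
(\ref{proj}) is a Borel event and Fubini's theorem applies. With $\beta$ as in
Lemma~\ref{exist}, fix $Z$ satisfying Lemmas~\ref{cuts} and~\ref{exist} and
Theorem~\ref{facts}(c). The set $S=\{t\in[0,1]:Z(t)\in F\}$ has dimension at most
$\beta/2$. Fix $W$ as in Lemma~\ref{exist} for this $S$.

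Suppose that $x\in\what K$ and $z(x)\notin z(K)$. Let $\Sigma$ be the component of
$\what K\setminus K$ containing $x$, and let $E$ be the outer boundary of
$z(\overline\Sigma)$. Then $E$ is connected, its convex hull contains $z(x)$, and
$E\subset z(K)$ by Lemma~\ref{trap}. So $E$ is neither a point nor a subset of the
convex set $z(L)$. It therefore contains a continuum disjoint from $z(L)$. This
continuum lies in $Z[0,1]$, so it contains a point $\zeta\in F$. The point $x_0$
given by Lemma~\ref{trap} is $\gamma(t_0)$ for some $t_0\in S$. By Lemma~\ref{exist},
$\Sigma$ lies in arbitrarily small neighborhoods of $x_0$. This is impossible, since
$x\in\Sigma$ and $x\neq x_0$. Thus (\ref{proj}) holds.

Now let $n\geq2$, with $L$ and $T$ still fixed. Let $\ell$ run through a countable
dense set of linear forms of norm one. Each $\ell$ is the first component of a linear
map $\pi:\cn\to\C^2$ for which $\pi\circ\gamma$ is a Brownian motion. As
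$\pi(\what K)\subset\what{\pi(K)}$, almost surely $\ell(\what K)=\ell(K)$ for all
these $\ell$. Hence $1/(\ell-\zeta)\in\sP(K)$ when $\zeta\notin\ell(K)$.

If a measure $\nu$ on $K$ annihilates $\sP(K)$, the Cauchy transform of $\ell_*\nu$
thus vanishes off $\ell(K)$, and so almost everywhere off $\ell(L)$ by
Theorem~\ref{facts}(a). Hence $\ell_*\nu$ is carried by $\ell(L)$. It follows that
$\varphi\circ\ell\in\sP(K)$ for each continuous $\varphi$ vanishing on $\ell(L)$.
These functions form a self-adjoint family that separates the points of
$K\setminus L$ and has no common zero there. By the Stone--Weierstrass theorem,
$\sP(K)$ contains the ideal $I$ of all continuous functions vanishing on $L$. If
evaluation at a point $x\in\what K$ does not annihilate $I$, then
$x\in K\setminus L$. If it does, then $|P(x)|\leq\max_L|P|$ for all polynomials $P$,
so $x\in L$. Thus $\what K=K$.

Almost surely this holds simultaneously for all integers $T$ and all convex polytopes
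$L$ with rational vertices, including the empty one. A continuous function on $\cn$
that vanishes near an arbitrary compact convex set $L$ vanishes on such a polytope
containing $L$. So the approximation assertion holds for all $T$ and $L$, and
polynomial convexity follows from it as before. This proves Theorems~\ref{convex}
and~\ref{arc}.

\pf{Proof of Corollary~\ref{loop}.}
For $s<1$ the law of the loop on $[0,s]$ is absolutely continuous with respect to
Wiener measure. So almost surely the loop is simple, and Theorem~\ref{convex} applies
to its restriction to each $[0,s]$. Given a closed ball $L$ about $0$, the rest of
the loop lies in $L$ when $s$ is near $1$. Hence $\sP(K)$ contains the continuous
functions vanishing near $0$. It also contains the constants, so $\sP(K)=\sC(K)$, and
therefore $\what K=K$.

\pf{Proof of Corollary~\ref{carleman}.}
Extend $f$ continuously to $\cn$. Let $L_k$ be the closed ball of radius $k$ about
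$0$, with $L_0=\emptyset$. Choose continuous functions $0\leq\chi_k\leq1$ with
$\chi_k=0$ on $L_{k-1}$, $\chi_k=1$ off $L_k$, and $\chi_1\equiv1$. Given $\ve_k>0$,
Theorem~\ref{convex} provides successively polynomials $P_k$ that are within $\ve_k$
of $\chi_k(f-P_1-\dots-P_{k-1})$ on $L_{k-1}\cup(\Gamma\cap L_{k+1})$. If
$\sum\ve_k<\infty$, then $g=\sum P_k$ is entire, and $|f-g|\leq\sum_{i\geq k}\ve_i$
at the points of $\Gamma\cap L_{k+1}$ where $\chi_k=1$. It suffices to let the
$\ve_k$ be small enough.

\pf{Proof of Lemma~\ref{trap}.}
Put $Y=\overline\Sigma$, so that $Y\setminus K=\Sigma$. For a compact set
$X\subset\C^2$ write $\partial X=Y\cap X\cap(K\cup bX)$. If $\psi$ is continuous and
plurisubharmonic near $Y\cap X$, then
\begin{equation}\label{max}
\sup_{Y\cap X}\psi\leq\sup_{\partial X}\psi.
\end{equation}
Otherwise, by smoothing $\psi$ and adding a small multiple of $|z|^2+|w|^2$, we get a
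strictly plurisubharmonic function whose maximum over $Y\cap X$ is attained at a
point $x\in\Sigma$ interior to $X$. Its Levi polynomial yields an entire function $h$
with $h(x)=1$ and $|h|<1$ on $Y\cap bB$, where $B$ is a small closed ball about $x$
disjoint from $K$. The component of $x$ in the polynomially convex set
$\what K\cap B$ lies in $\Sigma$. So $x$ belongs to an open and closed subset $G$ of
$\what K\cap B$ with $|h|<1$ on $G\cap bB$. By the Oka--Weil theorem,
$h1_G\in\sP(\what K\cap B)$. This contradicts Rossi's local maximum principle, by
which $x$ is in the hull of $\what K\cap bB$.

Next let $\ell$ be $z$ or $w$, and let $c$ be in the closure of the unbounded
component $\Omega$ of $\C\setminus\ell(Y\cap X)$. We claim that
\begin{equation}\label{barrier}
\psi\leq|\ell-c|^{1/4}\text{ on }\partial X\quad\Longrightarrow\quad
\psi\leq\sqrt2\,|\ell-c|^{1/4}\text{ on }Y\cap X.
\end{equation}
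By approximation we may assume that $c\in\Omega$, and we take $c=0$. Join $0$ to
$\infty$ by a path in $\Omega$, and let $\xi(s)$ be its first point of modulus $s$.
As in the classical $\cos\pi\rho$ theorem, put
$$v(y)=\frac1\pi\int_0^\infty\log\Bigl|1-\frac y{\xi(s)}\Bigr|\,d(s^{1/4}).$$
This function is harmonic off the path. The integrand lies between
$\log\bigl|1-|y|/s\bigr|$ and $\log(1+|y|/s)$, so
$\cot(\pi/4)|y|^{1/4}\leq v(y)\leq\csc(\pi/4)|y|^{1/4}$. Applying (\ref{max}) to
$\psi-v\circ\ell$ gives (\ref{barrier}).

Taking for $X$ a large ball and for $\psi$ a small positive constant, we see that
there must be a point $x_0\in Y\cap K$ with $z(x_0)=\zeta$. Let $Q$ be a trap at
$x_0$. We rename its coordinates $(z,w)$, so that $\zeta=0$.

By (T2) and (\ref{barrier}), $u(w)\leq\sqrt2|z|^{1/4}$ on $Y$. So $Y\cap Q$ has no
point over the horizontal sides of $\Pi$. At each point of $\partial Q$, therefore,
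$|z|=1$, or $|\re w|=1$, or $|z|\leq10^{-16}$. In all three cases the function
$$\psi=|z|^{1/8}-\re(w^2)-\tfrac1{50}$$
is at most $|z|^{1/4}$. Hence $\psi\leq\sqrt2|z|^{1/4}$ on $Y\cap Q$. This inequality
fails where $|z|=3^{-8}$ and $|\re w|\leq\frac13$, because
$\frac13-\frac19-\frac1{50}>\frac{\sqrt2}9$. Put
$$X=Q\cap\{|z|\leq3^{-8},\ |\re w|\leq\tfrac13\},\qquad
\sigma_\pm=\Pi\cap\{\re w=\pm\tfrac13\}.$$
We have shown that $w(Y\cap bX)\subset\sigma_-\cup\sigma_+$.

The rest is in the spirit of Kallin's lemma. Let $\omega:[a,b]\to\C$ be the
$w$-coordinate of the path in (T3), let $\tau$ be the distinguished time of its link,
and put
$$c=\omega(\tau),\qquad A=\sigma_-\cup\omega[a,\tau],\qquad
B=\omega[\tau,b]\cup\sigma_+.$$
Then $A\subset\{\re w<\frac13\}$, $B\subset\{\re w>\frac1{10}\}$, and
$A\cap B=\{c\}$. The set $A\setminus\{c\}$ is connected and contains points of
negative real part, so it misses $\what B$. Likewise $B\setminus\{c\}$ misses
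$\what A$. So $\what A\cap\what B$ has $c$ as its only boundary point and equals
$\{c\}$. By Janiszewski's theorem $\what A\cup\what B$ has connected complement. It
contains $w(\partial X)$, and hence $w(Y\cap X)$ by (\ref{max}). Also $c$ is a
boundary point of $\what A\cup\what B$, since a punctured disc is connected.

We may therefore use (\ref{barrier}) with $\ell=w$. If $\partial X$ has no point over
$c$, a small positive constant $\psi$ shows that $Y\cap X$ has none. Otherwise
$\partial X$ has just one such point $x_1$, and $x_1\in K$. For each $\ve>0$ a small
positive multiple of $|z-z(x_1)|-\ve$ then satisfies the hypothesis of
(\ref{barrier}), so $x_1$ is the only point of $Y\cap X$ over $c$. In either case
$w\neq c$ on $\Sigma\cap X$.

Thus $\Sigma_+=\Sigma\cap X\cap w^{-1}(\what A)$ is open and closed in
$\Sigma\cap X$. It has no point over $\sigma_+$, and it contains all points of
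$\Sigma\cap X$ with $|w|<\frac1{10}$. The reversed link gives a similar set
$\Sigma_-$ with no point over $\sigma_-$. The intersection $\Sigma_+\cap\Sigma_-$
misses $bX$, so it is open and closed in $\Sigma$. It is nonempty by (T1), since
$x_0\in\overline\Sigma$. Hence it is all of $\Sigma$, and $\Sigma\subset Q$.

\section{Crossing the Planar Brownian Trace.}
Here we prove Lemma~\ref{cuts}. It is closely related to the question of Balka,
Buczolich, and Elekes \cite{BBE} on the topological Hausdorff dimension of the trace.
For us it is only a tool, and a proof is included for want of a published reference.
Nested local sets of the free field were used for a similar purpose by Aru, Papon,
and Powell \cite{APP}.

Let $\Phi$ be a Gaussian free field with zero boundary values in a bounded Jordan
domain $V$, normalized as in \cite{AS}, and let $\lambda=\sqrt{\pi/8}$. We use three
results about it.
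\begin{itemize}
\item[(G1)] (\cite[Proposition~2]{ASW}, \cite[Section~3.1]{AS}.) If $a,b>0$ and
$a+b\geq2\lambda$, there is a unique thin local set $\bA_{-a,b}$ connected to $bV$
whose harmonic function takes only the values $-a$ and $b$. These values are the
\emph{labels} of the components of $V\setminus\bA_{-a,b}$. The set is a function of
$\Phi$, is conformally invariant in law, and increases with $b$. Given the set and
the labels, $\Phi$ is in each component the label plus an independent free field. A
fixed point of $V$ almost surely lies in a component, whose label has mean zero.
\item[(G2)] (\cite[Section~3.2.1]{AS}.) If $a+b=2\lambda$, the components are Jordan
domains whose boundaries meet $bV$. For fixed distinct $x,x'\in bV$, the set
$\bA_{-a,b}$ contains a level line $\eta$ from $x$ to $x'$ with the law
${\rm SLE}_4(-a/\lambda;a/\lambda-2)$. Let $\alpha$ be the closed boundary arc on the
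side of weight $-a/\lambda$. For each component of $\alpha\setminus\eta$, some
component of $V\setminus\bA_{-a,b}$ with label $-a$ has both end points of that arc
on its boundary.
\item[(G3)] (\cite{ALS1}, \cite{ALS2}.) The first passage set $\bA_{-a}$, which is
the closure of $\bigcup_b\bA_{-a,b}$, has in $V$ the law of a closed set containing
all the paths of a Poisson process of Brownian excursions from $bV$. The intensity of
this process is a positive multiple of the excursion measure.
\end{itemize}
The component in (G2) is the region between $\eta$ and the second level line of the
construction, which joins the two end points; that line has weight zero on the side
facing $\eta$ and so meets $\eta$ only at its ends. The set in (G3) is the closure of
the clusters that the excursions form with a critical Brownian loop soup.

Fix an integer $m\geq4$ with $8/m\leq\beta$, and put $a=2\lambda/m$.

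\begin{lem}\label{contact}
In {\rm(G2)}, almost surely $\dim(\eta\cap\alpha)\leq\beta$.
\end{lem}

\pf{Proof.}
First let $\eta$ be an ${\rm SLE}_4(\rho)$ in the upper half-plane with a single
force point at $0^+$, where $\rho=-2/m$. By \cite[Theorem~1.8]{MW}, it comes within
$\ve$ of $1$ with probability $\ve^{\kappa+o(1)}$, where
$\kappa=(\rho+2)^2/4=(1-1/m)^2>1/2$. Put $E=\eta\cap[1/k,k]$ with $k$ fixed. By
scaling, a dyadic interval $J$ meets $E$ with probability at most
$|J|^{\kappa+o(1)}$. In particular $\dim E\leq1-\kappa\leq2/m$ almost surely.

Let $f$ be a fixed bounded conformal map of the half-plane, continuous up to $\R$.
Put $d_J=|J|\max|f'|$, the maximum being over the square $J\times[|J|,2|J|]$. The
image of $f$ has finite area, so $\sum_Jd_J^2<\infty$ by the mean value inequality.
Hence only $O(2^{j/2})$ of the intervals of length $2^{-j}$ have $d_J>|J|^{1/4}$. By
the Borel--Cantelli lemma only finitely many such intervals meet $E$. Integrating
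$|f'|$ up, across, and down shows that $f|E$ is H\"older continuous with exponent
$1/4$. Thus $\dim f(\eta\cap(0,\infty))\leq8/m$ almost surely.

Now map $V$ to the half-plane, reflecting if necessary, so that $\alpha$ becomes
$[0,\infty]$. Let $U_t^-\leq\xi_t\leq U_t^+$ be the force points and driving function
of the level line. For rational $q>0$ let $\sigma_q$ be the first time after $q$ at
which $\xi=U^+$, and let $\sigma_q'$ be the next time at which $\xi=U^-$. Since
$U_t^-<U_t^+$ for $t>0$, every visit to $(0,\infty)$ occurs in one of the intervals
$[\sigma_q,\sigma_q')$. Condition on the curve up to $\sigma_q$ and map it out. By
Girsanov's theorem the law of the rest, before $\sigma'_q$, is locally absolutely
continuous with respect to that of the process with one force point. The case already
treated applies to each $q$, and the lemma follows.

\pf{Proof of Lemma~\ref{cuts}.}
Call a compact set $E\subset\C$ \emph{crossable} if there is an unbounded connected
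set $\sD$ with $0\in\sD$ and $\dim(\sD\cap E)\leq\beta$. We first show that the first
passage set $\bA=\bA_{-a}$ of a disc $D$ about $0$ is almost surely crossable.

Define \emph{cells} and their \emph{heights} recursively. The disc $D$ is a cell of
height $1$. In a cell of height $k\geq1$ take the set $\bA_{-a,2\lambda-a}$ of the
free field belonging to that cell. The complementary components are the
\emph{children} of the cell. They have height $k-1$ or $k+m-1$ according as the label
is $-a$ or $2\lambda-a$. Cells of height $0$ have no children. The labels along the
ancestry of a cell of height $k$ sum to $(k-1)a$.

Cells of height $0$ miss $\bA$. Indeed, stop after $r$ generations and let
$b>2r\lambda$. In each remaining cell whose labels sum to $h>-a$, adjoin
$\bA_{-a-h,b-h}$. By the uniqueness in (G1), as in \cite[Section~3.2.2]{AS}, the
result is $\bA_{-a,b}$. So a cell of height $0$ misses $\bA_{-a,b}$ for all large
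$b$.

We claim that for each cell $V$ there is a connected set $\sD(V)$ whose closure
contains $bV$ and which satisfies $\dim(\sD(V)\cap\bA)\leq\beta$. We use induction on
the height. For height $0$ take $\sD(V)=V$. For positive height choose, before
revealing the field in $V$, a point $x\in bV$ and a countable dense set of other
points $x'\in bV$. Almost surely (G2) and Lemma~\ref{contact} hold for all these
pairs in all cells. For a given $x'$, each component $J$ of $\alpha\setminus\eta$ has
its end points on the boundary of a child $V_J$ of lower height. The set
$$(\eta\cap\alpha)\cup\bigcup_J\sD(V_J)$$
is connected. For a continuous function from it to $\{0,1\}$ has the same value on
$\sD(V_J)$ and at both ends of $J$; so its restriction to $\eta\cap\alpha$ extends to
a continuous function $\alpha\to\{0,1\}$, which is constant. All these sets contain
$x$, and their union over $x'$ serves as $\sD(V)$.

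The heights of the cells $V_0=D\supset V_1\supset\cdots$ containing $0$ form a random
walk with mean zero whose only negative step is $-1$. So some $V_r$ has height $0$.
Take the union of $\sD(V_0),\dots,\sD(V_r)$, one point of each set
$bV_i\cap bV_{i+1}$, one point of $bD$, and $\C\setminus\overline D$. This connected
set shows that $\bA$ is crossable.

By Lusin's theorem the law of $\bA$ is carried by a countable union of families of
crossable sets, each compact in the Hausdorff metric. The compact subsets of their
members form a Borel family of crossable sets. By (G3), almost every path for the
excursion measure of $D$ belongs to this family. Under that measure the position at
time $1/k$ has a positive density in $D$, and the path continues as a Brownian motion
stopped on $bD$. Letting $D$ increase, we conclude that for a planar Brownian motion
$Z'$ with any starting point, all the sets $Z'[1/k,k]$ are almost surely crossable.

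Let $\mathscr F$ consist of the functions $z-q$ with $q\in\Q+i\Q$ and the functions
$e^\varphi$ with $\varphi$ a nonconstant polynomial over $\Q+i\Q$. By
Theorem~\ref{facts}(b), almost surely each set $E_{f,k}=f(Z[1/k,1])$, with
$f\in\mathscr F$, is crossed by some connected set $\sD_{f,k}$ as above. The set
$$F=\bigcup_{f,k}f^{-1}(\sD_{f,k}\cap E_{f,k})$$
has dimension at most $\beta$. Let $\Gamma\subset Z[0,1]$ be a continuum. Passing to
a subcontinuum that avoids $Z(0)$, we may suppose that $\Gamma\subset Z[1/k,1]$. To
see that $\Gamma$ meets $F$, it is enough to find $f\in\mathscr F$ such that
$f(\Gamma)$ separates $0$ from $\infty$.

If $\Gamma$ separates the plane, some $z-q$ will do. If not, then
$\sP(\Gamma)=\sC(\Gamma)$ by Lavrentiev's theorem, since $\Gamma$ has no interior.
Let $g$ map $\Gamma$ continuously onto $[0,1]$. There are subcontinua $\Gamma_1$ and
$\Gamma_2$ that $g$ maps onto $[0,\frac13]$ and $[\frac23,1]$. Let $\sigma$ be a path
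that maps these intervals onto the segments $[-3,3]$ and $2\pi i+[-3i,3i]$. Choose a
polynomial $\varphi$ over $\Q+i\Q$ with $|\varphi-\sigma\circ g|<1$ on $\Gamma$. The
continua $\varphi(\Gamma_1)$ and $\varphi(\Gamma_2)-2\pi i$ cross the square
$[-1,1]^2$ horizontally and vertically, so they meet. Thus $f=e^\varphi$ identifies
two points of $\Gamma$ at which $\varphi$ has different values. It follows that there
is no continuous logarithm on $f(\Gamma)$, for $\varphi-\log f$ would be constant on
$\Gamma$. Hence $f(\Gamma)$ separates $0$ from $\infty$, as required.

\section{Existence of Traps.}
We turn to Lemma~\ref{exist}. Extend $\gamma=(Z,W)$ to a two-sided Brownian motion.
The construction depends on a number $\theta\in(0,\frac14)$ and positive integers
$l_0$ and $l_1<l_2$. For $t\in[0,1]$ and $j\geq1$ put
$$I_j=[t-4^{-j},t+4^{-j}],\quad J_j=t+4^{-j}[\tfrac12,\tfrac12+\theta],\quad
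O_j=2^j\diam\gamma(I_j).$$
At scale $j$ we use the coordinates
$$z^*=2^j\theta^{-1}\bigl(z-Z(t)\bigr),\qquad
w^*=2^{j-l_0}\bigl(w-W(t-4^{-j})\bigr)-5,$$
in which $\gamma$ is written $(Z^*,W^*)$. Let
$$R=\{|w+5|\leq2\}\cup\{-5\leq\re w\leq3,\ |\im w|\leq\tfrac1{20}\}.$$
Call a continuous subharmonic function $u$ on $\C$ \emph{admissible} if $u=0$ on $R$,
$u\geq3$ on the horizontal sides of $\Pi$, and $u(w)\leq C_1(1+|w|)^{1/8}$. Here
$C_1\geq1$ is the absolute constant of Lemma~\ref{green} below.

The index $j$ is \emph{prepared} for $t$ if the following hold.
\begin{itemize}
\item[(P1)] $|W^*(t+4^{-j})+5|\leq1$, while $|Z^*|\geq2$ on $J_j$ and
$|Z^*|\leq10^{-17}$ on $I_{j+l_1}$.
\item[(P2)] $|Z^*(s)|\geq2$ whenever $s\in[0,1]\setminus I_j$ and $W^*(s)\in\Pi$.
\item[(P3)] Some admissible $u$ satisfies $u(W^*)\leq|Z^*|^{1/4}$ on
$[0,1]\setminus I_j$.
\end{itemize}
A prepared index is \emph{successful} if, in addition:
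\begin{itemize}
\item[(S1)] $W^*\in R$ on $I_j\setminus I_{j+l_2}$, and $W^*\notin\Pi$ on
$I_j\setminus(I_{j+l_1}\cup J_j)$.
\item[(S2)] $W^*$ is a reversed link on the left component of
$I_{j+l_1}\setminus{\rm int}\,I_{j+l_2}$ and a link on the right one, and
$|W^*|<\frac1{40}$ at the end points of $I_{j+l_2}$.
\end{itemize}
Thus at a successful scale $W^*$ crosses $\Pi$ quickly near time $t$, and it returns
during $J_j$, when $Z^*$ is far from $0$.

Let $\sG_j$ be the completed $\sigma$-field generated by $Z$ and the differences
$W(s)-W(s')$ with $s,s'\notin{\rm int}\,I_j$. These fields increase with $j$. The
event that $j$ is prepared is in $\sG_j$, and the event that it is successful is in
$\sG_{j+l_2}$. (The conditions define analytic sets of paths, and these are
measurable after completion.)

\begin{lem}\label{prepared}
There are $C_0$, $l_0$, $\theta$, and $l_1$ such that almost surely, for all large
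$M$ and all $t\in[0,1]\cap4^{-M}\mathbb Z$, we have $\sum_{j=1}^MO_j\leq C_0M$ and at
least $M/2$ of the indices $j\leq M$ are prepared.
\end{lem}

\begin{lem}\label{success}
Given $l_0$, $\theta$, and $l_1$, there is a $p>0$, independent of $t$, $j$, and
$l_2$, such that $\bP(j\text{ is successful}\mid\sG_j)\geq p$ on the event that $j$
is prepared.
\end{lem}

Granting these for the moment, we finish the argument.

\pf{Proof of Lemma~\ref{exist}.}
Choose $l_2>l_1$ with $40C_02^{-l_2}\leq p/16$, and put $\beta=p/(8l_2\log4)$. For
fixed $t$ the variables
$$X_j=\exp\bigl(\tfrac p2\,1_{\{j\text{ prepared}\}}
-1_{\{j\text{ successful}\}}\bigr)$$
are $\sG_{j+l_2}$-measurable, and $\bE(X_j\mid\sG_j)\leq1$ by Lemma~\ref{success}.
So, given $Z$, their product over a residue class modulo $l_2$ has mean at most one.
By H\"older's inequality $\bE(\prod_{j\leq M}X_j^{1/l_2}\mid Z)\leq1$. Call a
$4$-adic interval $[t,t+4^{-M}]$ \emph{bad} if at least $M/2$ indices $j\leq M$ are
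prepared for $t$ but at most $pM/8$ are successful. Given $Z$, the probability of
this is at most $e^{-pM/(8l_2)}=(4^{-M})^\beta$.

Fix $Z$ for which these bounds hold and for which Lemma~\ref{prepared} holds for
almost every $W$. If $\dim S<\beta$, there is a family of $4$-adic intervals $J$ with
$\sum|J|^\beta<\infty$ such that each point of $S$ lies in arbitrarily short members.
For almost every $W$ only finitely many members are bad. So if $t_0\in S$, there are
arbitrarily large $M$, and points $t$ with $|t-t_0|\leq4^{-M}$, for which more than
$pM/8$ indices $j\leq M$ are successful. At most $l_2+pM/16$ of these have $j>M-l_2$
or $O_{j+l_2}\geq2^{l_2}/40$. We thus obtain pairs $(t,j)$, with $j$ arbitrarily
large, such that $j$ is successful, $t_0\in I_{j+l_2}$, and $|W^*|<\frac1{20}$ on
$I_{j+l_2}$.

For large $j$ the coordinates $z'=z^*-Z^*(t_0)$ and $w'=w^*$ then define a trap $Q$.
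Condition (T1) is clear. For (T2) use $u-1$, with $u$ from (P3). The required
inequality holds on $\gamma(I_j)$ because $W^*(I_j)\subset R$. It holds on the rest
of $\gamma[0,1]$ because $|z^*-z'|\leq1$. It holds on $L$ because there $|z'|$ is at
least a fixed multiple of $2^j$, whereas $u(w')=O(2^{j/8})$. Finally, $Q$ misses $L$,
and $Q\cap\gamma[0,1]\subset\gamma(I_{j+l_1})$ by (P1), (P2), and (S1). So (T3)
follows from (P1) and (S2). The diameter of $Q$ is $O(2^{-j})$, which completes the
proof.

\pf{Proof of Lemma~\ref{success}.}
Let $B$ be a planar Brownian motion. We first show that for any $T>0$, with positive
probability,
\begin{equation}\label{link}
\begin{gathered}
|B(T)-2|<\tfrac1{100},\text{ and for all }|x|\leq\tfrac1{40}\\
\text{the path }x+B|[0,T]\text{ is a link in the interior of }R.
\end{gathered}
\end{equation}
If $\tau$ is a cut time and $B(s)=B(\tau)$ for some $s\neq\tau$ in $[0,1]$, then no
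cut time lies strictly between $s$ and $\tau$. This is possible for only countably
many $\tau$. So by Theorem~\ref{facts}(d) there is a cut time $\tau$ for which
$B(\tau)$ is visited just once. Take a small disc about $B(\tau)$, and let
$s_0<\tau<s_1$ be the nearest times at which $B$ is on its boundary. For rational
$q_0,q_1\in(s_0,s_1)$ close to $s_0,s_1$, let $\Lambda_i$ be the outward radial ray
from $B(q_i)$. Then
$$\Lambda_0\cup B[q_0,\tau),\qquad\{B(\tau)\},\qquad B(\tau,q_1]\cup\Lambda_1$$
are pairwise disjoint. By countability and scaling, on any fixed time interval there
is a positive probability that such a time and such rays exist.

For small $\ve$ it follows that, with positive probability, they exist on
$[T/2,T/2+\ve]$ and this piece of path lies within $\frac1{200}$ of the point
$\frac15$. Once the rays leave that disc, continue them by disjoint arcs outside it,
within $|\im w|<\frac1{100}$. Lead $\Lambda_0$ to $0$ within $-0.01<\re w<0.21$, and
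lead $\Lambda_1$ to $2$ within $0.19<\re w<2.1$. Given the middle piece, the earlier
and later parts of $B|[0,T]$ follow these two arcs as closely as we please with
positive probability. This proves (\ref{link}).

Rescale $I_j$ to $[-1,1]$, and put $h=4^{-l_1}$. Given $\sG_j$, with $j$ prepared,
$W^*$ is a Brownian bridge of fixed variance from $-5$ to a point of the disc
$|w+5|\leq1$. The index is successful, for every $l_2>l_1$, if $W^*$ remains in $R$
and does the following in turn:
\begin{itemize}
\item[(i)] it avoids $\Pi$ on $[-1,-h]$ and is a reversed link on $[-h,-h/4]$;
\item[(ii)] it has modulus less than $\frac1{40}$ on $[-h/4,h/4]$;
\item[(iii)] it is a link on $[h/4,h]$ and avoids $\Pi$ on $[h,\frac12]$;
\item[(iv)] it stays within $1$ of $-5$ on $[\frac12+\theta,\frac34]$;
\item[(v)] it stays within $2$ of $-5$ on $[\frac34,1]$.
\end{itemize}
For an unconditioned Brownian motion the requirements up to time $\frac34$ have
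positive probability. Indeed, apply (\ref{link}) to the increments on the two link
intervals, and then use the support theorem on the other intervals. On this event the
density of the bridge on $[-1,\frac34]$ with respect to Brownian motion is bounded
below, as is the conditional probability of (v), uniformly in the end point. The
lemma follows.
\medskip

The difficulty in Lemma~\ref{prepared} is that $Z$ returns very close to $Z(t)$ at
times far from $t$. Condition (P3) forces $u$ to be nearly zero at the corresponding
values of $W^*$. The next lemma shows that these values are sparse, and the one after
it constructs $u$.

Fix $t$ and $\delta>0$, and translate so that $\gamma(t)=0$. For integers $k$ and
$n\geq0$ put
$$H_{k,n}=\{|z|\leq\delta e^{-n}2^k,\ 2^k\leq|w|\leq2^{k+1}\}.$$
Let $n_k$ be the least $n$ such that $w(\gamma[0,1]\cap H_{k,n})$ can be covered by
$n$ closed discs of radius $2^k/(100n)$. For $n=0$ this means that the set is empty,
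and $n_k=\infty$ if no $n$ will do.

\begin{lem}\label{returns}
For each $\ve>0$ there is a $\delta>0$ such that
$\bP(\sum_{|k|\leq M}n_k>\ve M)\leq16^{-M}$ for all large $M$, uniformly in $t$.
\end{lem}

\pf{Proof.}
Put $N=\lceil\ve M/2\rceil$. On the event in question there are integers
$0\leq m_k\leq n_k$, $|k|\leq M$, with sum $N$, that are nonzero only for $k$ of one
parity. There are at most $2^{2M+1+N}$ possible vectors $(m_k)$; fix one. For
$m_k\geq1$ put $H_k=H_{k,m_k-1}$ and $d_k=2^k/(200m_k)$. If $n_k\geq m_k$, then
$\gamma$ visits $m_k$ points of $H_k$ whose $w$-coordinates are more than $2d_k$
apart.

A Brownian motion started at $(z_0,w_0)$ hits $H_k\cap\{|w-w_0|\geq d_k\}$ with
probability at most
\begin{equation}\label{hit}
q\,\min(1,4^k/|w_0|^2),
\end{equation}
where $q=q(\delta)\to0$ as $\delta\to0$. To see this, scale so that $k=0$ and
consider the positive superharmonic function on $\R^4$ given by
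$$U(z,w)=\int_{|\xi|\leq3,\ |\xi-w_0|\geq d_0/2}\frac{dA(\xi)}{|z|^2+|w-\xi|^2}.$$
On the target, integration over $|\xi-w|\leq d_0/2$ gives
$$U\geq2\pi\bigl(\log(1/\delta)+m_0-1-\log(400m_0)\bigr).$$
At the starting point $U\leq C\log(2m_0)\min(1,|w_0|^{-2})$. The quotient bounds the
hitting probability, and this gives (\ref{hit}) uniformly in $m_0$.

Follow one of the two halves of $\gamma$ issuing from time $t$. Let $\sigma_1$ be the
first time it is in $\bigcup H_k$. Let $\sigma_{i+1}$ be the first time after
$\sigma_i$ that it is in $H_k\cap\{|w-W(\sigma_i)|\geq d_k\}$ for some $k$. Define
$k_i$ by $\gamma(\sigma_i)\in H_{k_i}$. By (\ref{hit}), the conditional mean of
$2^{k_i-k_{i+1}}1_{\{\sigma_{i+1}<\infty\}}$, given the path up to $\sigma_i$, is at
most
$$q\sum_k2^{k_i-k}\min(1,4^{k-k_i})\leq3q.$$
Since $k_i-k_1\leq2M$, we get $\bP(\sigma_i<\infty)\leq4^M(3q)^{i-1}$. Each interval
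$[\sigma_i,\sigma_{i+1})$ accounts for at most one of the $N$ separated points, and
one half of $\gamma$ visits at least $N/2$ of them. So the probability to be
estimated is at most $2^{2M+2+N}4^M(3q)^{N/2-1}$. For small $\delta$ and large $M$
this is less than $16^{-M}$.

\begin{lem}\label{green}
There are absolute constants $\ve_0\in(0,\frac1{20})$ and $C_1\geq1$ with the
following property. Let $|c+5|\leq1$. Let $m_0,m_1,\dots$ be nonnegative integers,
almost all zero, with $m_0+\dots+m_k\leq\ve_0k$ for all $k$. Let $E_k$ be a union of
at most $m_k$ closed discs of radius $2^k/(100m_k)$, each meeting
$\{2^k\leq|w-c|\leq2^{k+1}\}$. Then some admissible function vanishes on every $E_k$.
\end{lem}

\pf{Proof.}
Let $E=R\cup\bigcup E_k$. Let $g$ be the Green function, with pole at infinity, of
the unbounded component of $\C\setminus E$, extended by zero. It is continuous,
subharmonic, and nonnegative, and it is harmonic off $E$. Let $\mu_k$ be its mean on
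$|w-c|=2^k$. Note that $R\subset\{|w-c|<10\}$ and that $m_k=0$ for $k\leq20$.

For $k\geq6$ put $N_k=m_{k-2}+\dots+m_{k+2}$ and $d=2^k/(100(1+N_k))$. The only parts
of $E$ within $d$ of the annulus $2^{k-1}\leq|w-c|\leq2^{k+2}$ belong to
$E_{k-2},\dots,E_{k+2}$. If each of their discs has its radius increased by $d$, the
radii still sum to less than $2^k/10$. So the enlarged discs miss a circle about $c$
with radius in $[2^{k-1},2^k]$, a circle with radius in $[2^{k+1},2^{k+2}]$, and a
radial segment joining the two. Harnack's inequality along these curves, and the
monotonicity of the means, give
$$\mu_{k+1}\leq e^{C(1+N_k)}\mu_k.$$
In particular $\mu_6>0$. If $k\geq36$ and $m_i=0$ for $k-32\leq i\leq k+2$, then
$\mu_i$ is a nonnegative affine function of $i$ for $k-30\leq i\leq k+1$. In that
case $\mu_{k+1}\leq\frac{31}{30}\mu_k\leq2^{1/16}\mu_k$. Together these bounds yield
$$\mu_k\leq C\,2^{k/16}\exp\Bigl(C\sum_{i\leq k+2}m_i\Bigr)\mu_6
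\leq C'2^{k/8}\mu_6$$
if $\ve_0$ is small. The Poisson formula gives $g\leq3\mu_{k+1}$ on $|w-c|\leq2^k$,
so $g(w)\leq C\mu_6(1+|w|)^{1/8}$. By Harnack's inequality in
$\{|w-c|<2^8\}\setminus R$, we have $g\geq\mu_6/C$ on the horizontal sides of $\Pi$.
All the constants are absolute, so a multiple of $g$ is as required.

\pf{Proof of Lemma~\ref{prepared}.}
Fix $t$. We choose the constants so that each of three events has probability at
least $1-16^{-M}$ for large $M$.

Let $\xi_i$ be $2^i$ times the sum of the diameters of the images under $\gamma$ of
the two components of $I_i\setminus I_{i+1}$. The $\xi_i$ are independent and
identically distributed with Gaussian tails, and $O_j\leq\sum_{i\geq j}2^{j-i}\xi_i$.
So $\sum_{j\leq M}O_j\leq\sum c_i\xi_i$, where $0\leq c_i\leq2$ and $\sum c_i=2M$. By
Jensen's inequality the exponential of this sum has mean at most
$(\bE e^{2\xi_1})^M$. Thus for large $C_0$ we may take as the first event
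\begin{equation}\label{e1}
\sum_{j=1}^MO_j\leq C_0M.
\end{equation}
Choose $l_0$ with $2^{l_0}\geq10C_0$. By Lemma~\ref{returns}, we can choose $\delta$
so that the second event is
\begin{equation}\label{e2}
(1+1/\ve_0)\sum_{|k|\leq M}n_k\leq M/10.
\end{equation}
Given $Z$ up to time $t+4^{-j-1}$, the variable $2^j(Z(t+4^{-j}/2)-Z(t))$ has a
bounded density. So the conditional probability that $\min_{J_j}|Z^*|<2$ is at most a
number $q'(\theta)$ that tends to zero with $\theta$. The conditioning determines the
corresponding events for all larger indices. Hence the third event,
\begin{equation}\label{e3}
\min_{J_j}|Z^*|<2\ \text{ for at most $M/10$ indices }j\leq M,
\end{equation}
fails with probability at most $2^Mq'(\theta)^{M/10}$. Choose $\theta$ so that this
is at most $16^{-M}$ and so that $\delta/\theta\geq(2C_1)^4$. Then choose $l_1$ with
$10^{-17}\theta2^{l_1}\geq10C_0$.

By the Borel--Cantelli lemma, almost surely (\ref{e1})--(\ref{e3}) hold for all large
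$M$ and all $t\in[0,1]\cap4^{-M}\mathbb Z$. We may also assume that $M\geq l_0$ and
$\diam\gamma[0,1]<2^M$. By (\ref{e1}) and (\ref{e3}), all but $3M/10+l_1$ indices
$j\leq M$ satisfy (P1) and $O_j\leq2^{l_0}$.

Call $k_0\in[-M,M]$ \emph{exceptional} if $n_{k_0}+\dots+n_{k_0+i}>\ve_0i$ for some
$0\leq i\leq M-k_0$. The interval $[k_0,k_0+i]$ then contains at most $1+1/\ve_0$
times as many integers as this sum. Proceeding from the left, we can cover the
exceptional values by disjoint intervals of this kind. By (\ref{e2}) there are at
most $M/10$ exceptional values. For large $M$, therefore, at least $M/2$ indices $j$
satisfy (P1) and $O_j\leq2^{l_0}$ and are such that $k_0=l_0-j$ is not exceptional.
We show that these indices are prepared.

Apply Lemma~\ref{green} in the coordinate $w^*$ with $c=W^*(t)$. Take $m_k=n_{k_0+k}$
when $k_0+k\leq M$ and $m_k=0$ otherwise, and let $E_k$ be the union of the discs in
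the definition of $n_{k_0+k}$. Let $u$ be the resulting function, and let
$s\in[0,1]$. If $|W^*(s)-c|\leq1$, then $W^*(s)\in R\setminus\Pi$, and there is
nothing to prove. Otherwise $2^k\leq|W^*(s)-c|\leq2^{k+1}$ for some $k\geq0$ with
$k_0+k\leq M$. If $W^*(s)\in E_k$, then $u(W^*(s))=0$, and $W^*(s)\notin\Pi$ because
$k>20$. If $W^*(s)\notin E_k$, then by the definition of $n_{k_0+k}$,
$$|Z^*(s)|\geq(\delta/\theta)e^{-m_k}2^k\geq(2C_1)^4\,2^{k/2}.$$
So $|Z^*(s)|\geq2$, and
$$u(W^*(s))\leq C_1(7+2^{k+1})^{1/8}\leq2C_12^{k/8}\leq|Z^*(s)|^{1/4}.$$
Thus (P2) and (P3) hold. This proves Lemma~\ref{prepared}, and with it all the
results of Section~3.

\bigskip
\noindent\emph{2020 Mathematics Subject Classification.} Primary 32E20; Secondary
32E30, 60J65, 60J67.

\noindent\emph{Key Words and Phrases.} polynomial convexity, Brownian motion, uniform
algebra, Carleman approximation, Gaussian free field.

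\end{document}
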